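\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\sD}{\mathsf D}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[A local limit theorem for Littlewood polynomials]{Counting Littlewood Polynomials by Their Zeros in the Unit Disk: A Local Limit Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

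\begin{document}
\begin{abstract}
We prove that the proportion of polynomials of degree $n$ with coefficients $\pm1$ that have exactly $k$ zeros in the unit disk is
\[
(2\pi c_Ln)^{-1/2}e^{-(k-n/2)^2/(2c_Ln)}+O(n^{-1/2-c}),
\]
uniformly in $k$, where $c>0$ and $c_L=0.13923\ldots$ is an explicit integral. The same formula holds for the polynomials that also have no zero on the unit circle. For this count, the subject of Erd\H{o}s Problem \#522, the strong law and the variance were known. Our theorem gives the central limit theorem and refines it to individual values. The main step is a bound for the characteristic function far beyond the range of Gaussian approximation. We prove it by applying the Cauchy--Schwarz inequality logarithmically many times, with conditional resamplings that confine the problem to a few short arcs.
\end{abstract}
\maketitle

\section{Introduction}

Let $\epsilon_0,\dots,\epsilon_n$ be independent uniform signs, and let
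\[
f_n(z)=\sum_{j=0}^n\epsilon_jz^j
\]
be the corresponding random Littlewood polynomial. Denote by $\nu_n$ the number of its zeros with $|z|\le1$ and by $B_n$ the number with $|z|=1$, both with multiplicity. Put $D_n=\nu_n-n/2$.

Erd\H{o}s \cite{Er} asked whether $\nu_n/n\to\frac12$ almost surely. Yakir \cite{Ya} obtained convergence in probability. Kawada \cite{Ka} obtained almost-sure convergence and showed that $\Var\nu_n\sim c_Ln$, where
\[
c_L=\frac1\pi\int_\R\frac{r'(u)^2}{1-r(u)^2}\dd u-\frac16=0.13923\ldots,\qquad r(u)=\frac{\sin(u/2)}{u/2}.
\]
This constant is positive because $\int r'^2=\pi/6$ by Plancherel's theorem.

The exact value of $\nu_n$ has been studied in number theory. Borwein, Choi, Ferguson and Jankauskas \cite{BCFJ} asked for which $k$ some Littlewood polynomial has $\nu_n=k$ and $B_n=0$. Hare and Jankauskas \cite{HJ} enumerated these polynomials for $n\le31$ and raised the question of their statistical distribution. We determine this distribution asymptotically, one value of $k$ at a time.

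\subsection{The local limit theorem}
Put
\[
p_n(k)=\frac1{\sqrt{2\pi c_Ln}}\exp\Bigl(-\frac{(k-n/2)^2}{2c_Ln}\Bigr).
\]

\begin{theorem}[Local limit theorem]\label{thm:main}
Uniformly in $k\in\Z$,
\[
\Prob(\nu_n=k)=p_n(k)+O\bigl(n^{-1/2-1/20000}\bigr).
\]
The same estimate holds for $\Prob(\nu_n=k,\ B_n=0)$.
\end{theorem}

The main term dominates for $|k-n/2|\le c\sqrt{n\log n}$. We have not tried to optimize the exponent.

\begin{corollary}\label{cor:main}
\begin{enumerate}[label=\textup{(\roman*)}]
\item For even $n\to\infty$, the number of Littlewood polynomials of degree $n$ with exactly half of their zeros in $|z|<1$ and half in $|z|>1$ is asymptotic to $2^{n+1}/\sqrt{2\pi c_Ln}$.
\item $\sum_{k\in\Z}|\Prob(\nu_n=k)-p_n(k)|=O(n^{-1/20000}\log n)$. In particular $D_n/\sqrt{c_Ln}$ converges in law to a standard Gaussian, and $\nu_n$ is asymptotically equidistributed modulo every fixed integer.
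\end{enumerate}
\end{corollary}

\subsection{The characteristic function}
Smoothing and normal approximation describe $\E e^{it\nu_n}$ only for $|t|$ slightly beyond $n^{-1/2}$. Theorem~\ref{thm:main} needs all $t$, and most of the paper is devoted to the following bound.

\begin{theorem}[Decay of the characteristic function]\label{thm:minor}
For every $\tau>0$ and all $n\ge n_0(\tau)$,
\[
|\E e^{it\nu_n}|\le n^{-3/4}\qquad\text{whenever }\dist(t,\pi\Z)\ge n^{-1/2+\tau}.
\]
The same bound holds for $\E[e^{it\nu_n}\ind_{B_n=0}]$.
\end{theorem}

The point $t=\pi$ is treated separately. Nonreal zeros come in conjugate pairs, so
\begin{equation}\label{eq:parity}
(-1)^{\nu_n}=\sgn f_n(1)\,\sgn f_n(-1)\qquad\text{if }f_n(\pm1)\ne0 .
\end{equation}
Theorem~\ref{thm:minor} must rule out any identity that would fix or bias $\nu_n$ modulo another integer.

\subsection{Ideas of the proofs}
With continuously distributed coefficients, one zero can be pushed across the circle while the others stay fixed. Signs offer no such move. Heuristically, changing one sign already sends about $\sqrt n$ zeros across the circle, at places spread all around it. We have to show that the contributions of different arcs do not conspire.

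Following \cite{Ka}, we condition on the imaginary part $V$ of $\frac12e^{-in\theta/2}f_n(e^{i\theta})$. Then $D_n$ is a signed sum of $\sgn U(\zeta)$ over the zeros $\zeta$ of $V$, where the real part $U$ is still a sum of independent signs. The proof has three further ingredients.

First, on a bounded number of polynomially short arcs, $U$ has a Gaussian summand up to an error $n^{-5}$. Lagrange interpolation at the zeros of $V$ turns this summand into independent noise at many individual zeros. This would prove the theorem if the rest of the circle did not contribute.

Second, we suppress the rest of the circle. Each use of the Cauchy--Schwarz inequality resamples a block of signs and replaces $\sgn$ by a finite difference. We resample conditionally on the values of the block on an arc of length about $1/\log n$, so the difference nearly vanishes on that arc. An entropy estimate shows that it survives at most other angles. After $O(\log n)$ steps, the sum of the iterated differences is dominated by a few short arcs.

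Third, the suppressed part is still far from zero. We show that its exponential is close to a function of small factorization norm, and one last use of Cauchy--Schwarz removes it.

\subsection{Related work}
The closest work is Kawada's \cite{Ka}. It proves a central limit theorem for Gaussian coefficients and the variance formula for signs. We use its bounds on local zero counts and on zeros on the circle, and its smooth approximation of $D_n$. These inputs are stated in Lemma~\ref{lem:regular} and Proposition~\ref{prop:kawada}. The conditioning on $V$, and the use of a Gaussian H\"older inequality and of convex concentration for crossing sums, also come from \cite{Ka}. For real zeros with non-Gaussian coefficients, central limit theorems are known for Kac polynomials \cite{Ma} and Weyl polynomials \cite{AN}. We know of no earlier local limit theorem for the number of zeros of a random polynomial with discrete coefficients.

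Iterated Cauchy--Schwarz is used in the local limit theorems for subgraph counts of Berkowitz \cite{Be} and of Sah and Sawhney \cite{SS}, where it lowers the degree of a polynomial. Our use is closer to the discrepancy method of communication complexity \cite{BNS,LS}, from which we also take the factorization norm. The polynomial in Lemma~\ref{lem:factor} is of a kind familiar from approximate degree \cite{NS}. Differencing arguments for the characteristic functions of sign polynomials appear in \cite{KS,CN,DNN}. Lemma~\ref{lem:label} is a finite version of the Kolmogorov--Szeg\H{o} relation between prediction and the logarithm of the spectral density.

\subsection{Organization}
Section~\ref{sec:pre} sets up the crossing sum. Sections~\ref{sec:gauss}, \ref{sec:resample} and~\ref{sec:factor} supply the three ingredients above. Section~\ref{sec:minor} proves Theorem~\ref{thm:minor}, and Section~\ref{sec:major} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:main}.

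In Sections~\ref{sec:pre}--\ref{sec:minor}, $K\ge2$ is an absolute integer fixed in Proposition~\ref{prop:cover}, and $\eta>0$ is sufficiently small in terms of $\tau$ and absolute constants. We put
\[
\beta=\frac\eta{100K},\qquad\delta=\frac\beta{20K^2},\qquad\kappa=n^{-\delta},\qquad\ell=\lceil n^{2\beta}\rceil,\qquad M=n^{12\delta}.
\]
The degree $n$ is large in terms of $\eta$. Constants $C,c>0$ may depend on $\eta$ unless they are called absolute.

\section{Preliminaries}\label{sec:pre}

An error of one in the count is not acceptable here, so we need an exact crossing formula that allows zeros on the circle. We then record the properties of the conditioning that hold with high probability.

\subsection{Signed crossings}
Let $\Lambda=\{n/2-j:0\le j\le n/2\}$. Then $e^{-in\theta/2}f_n(e^{i\theta})=2(U(\theta)+iV(\theta))$, where
\[
U(\theta)=\sum_{\lambda\in\Lambda}u_\lambda\cos\lambda\theta,\qquad V(\theta)=\sum_{\lambda\in\Lambda}v_\lambda\sin\lambda\theta .
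\]
Here $u_\lambda,v_\lambda=\frac12(\epsilon_{n/2+\lambda}\pm\epsilon_{n/2-\lambda})$ for $\lambda>0$, and $u_0=\frac12\epsilon_{n/2}$, $v_0=0$ if $n$ is even. When $V\not\equiv0$, let $\mathcal Z$ be the set of zeros of $V$ in $(0,\pi)$. It has at most $n$ elements. For $\zeta\in\mathcal Z$ put $o_\zeta=\frac12(\sgn V(\zeta+)-\sgn V(\zeta-))$.

\begin{lemma}[Exact crossing formula]\label{lem:cross}
If $V\not\equiv0$, then $D_n=\sum_\zeta c_\zeta$, summed over the zeros of $V$ in $[0,\pi]$, with the following properties. At a zero of order $m$, the number $c_\zeta$ is determined by $V$ and the signs, in $\{-1,0,1\}$, of $U(\zeta),\dots,U^{(m-1)}(\zeta)$. If $\zeta\in\mathcal Z$ and $U(\zeta)\ne0$, then $c_\zeta=o_\zeta\sgn U(\zeta)$.
\end{lemma}

\begin{proof}
The function $\rho=U/V$ is odd and $2\pi$-periodic. With $z=e^{i\theta}$,
\[
\Re\frac{zf_n'(z)}{f_n(z)}-\frac n2=\frac{UV'-VU'}{U^2+V^2}=-(\arctan\rho)'
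\]
outside a finite set. The mean of $\Re(z/(z-a))$ over the circle is $1$, $\frac12$ or $0$ as $|a|<1$, $|a|=1$ or $|a|>1$. So the left side has mean $D_n-B_n/2$. The right side has mean $\frac14\sum(\sgn\rho(\zeta+)-\sgn\rho(\zeta-))$, summed over the poles of $\rho$ in a period. Moreover, $B_n$ is the sum over a period of the smaller of the orders of vanishing of $U$ and $V$. Each summand is determined by the stated signs, and the summands at $\zeta$ and $-\zeta$ agree.
\end{proof}

\subsection{The environment}
Color each $\lambda>0$ with $v_\lambda=0$ red or blue by an independent fair coin. The \emph{environment} $\mathcal E$ consists of $(v_\lambda)$ and the colors. Given $\mathcal E$, the $u_\lambda$ with colored $\lambda$ are independent uniform signs, independent of $u_0$, and the other $u_\lambda$ with $\lambda>0$ vanish. Red signs will provide Gaussian components, and blue signs will be resampled. A \emph{run} is a set of consecutive elements of $\Lambda$.

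\begin{lemma}[Regular environments]\label{lem:regular}
With probability $1-O(n^{-3})$, we have $\|U\|_\infty\le\sqrt n\log n$ and the environment is \emph{regular}, in the following sense.
\begin{enumerate}[label=\textup{(R\arabic*)}]
\item $V\not\equiv0$, and every interval of length $1/n$ contains at most $C\log n$ zeros of $V$, with multiplicity.
\item $\|V\|_\infty\le\sqrt n\log n$.
\item Let $\chi$ be the indicator of either color. For all integers $0\le m\le\log\log n$ and $q\ge1$, all real $\alpha$, and all runs $J$ with $J+mq\subset\Lambda$,
\[
\Bigl|\sum_{\lambda\in J}\bigl(\chi_\lambda\chi_{\lambda+q}\cdots\chi_{\lambda+mq}-4^{-m-1}\bigr)e^{i\lambda\alpha}\Bigr|\le|J|^{1/2}\log n .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Property (R1) is \cite[Lemma 7.5]{Ka}. The bounds on $U$ and $V$ follow from Hoeffding's inequality on a net of mesh $n^{-3}$. The $\chi_\lambda$, $\lambda>0$, are independent with mean $\frac14$, and each enters at most $m+1$ terms of the sum in (R3). By the bounded differences inequality, the sum exceeds half the stated bound with probability at most $4\exp(-c(m+1)^{-3}\log^2n)$. Take a union bound over $m,q,J$ and the same net.
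\end{proof}

From now on, statements that involve $\mathcal Z$ or the colors refer to a fixed regular environment, except in Lemma~\ref{lem:steep}.

\subsection{Sampling and concentration}
Let $T(\theta)=\sum_\lambda a_\lambda e^{i\lambda\theta}$ have frequencies in $\frac12\Z\cap[-n,n]$. On an interval $I$ of length $1/n$ we have $\sup_I|T|^2\le2n\int_I(|T|^2+n^{-2}|T'|^2)$. With (R1) and Parseval's identity this gives the large sieve bound
\begin{equation}\label{eq:sieve}
\sum_{\zeta\in\mathcal Z}|T(\zeta)|^2\le Cn\log n\sum_\lambda|a_\lambda|^2 .
\end{equation}

\begin{lemma}\label{lem:convex}
Let $(g_\lambda)$ be a real random vector whose restrictions to the parts of a partition of $\Lambda$ are independent and have norm at most $2\sqrt\ell$. Put $a(\theta)=\sum g_\lambda\cos\lambda\theta$ and $F=\sum_{\zeta\in\mathcal Z}\psi_\zeta(a(\zeta))$, where each $\psi_\zeta$ is a difference of two convex $\mathsf L$-Lipschitz functions. Then
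\[
\Prob(|F-\E F|>x)\le C\exp\Bigl(-\frac{cx^2}{\mathsf L^2n^2\ell\log n}\Bigr).
\]
\end{lemma}

\begin{proof}
By Cauchy--Schwarz and \eqref{eq:sieve}, $F$ is a difference of two convex functions of $(g_\lambda)$ with Lipschitz constant $C\mathsf Ln\sqrt{\log n}$. Apply to each of them Talagrand's concentration inequality for convex Lipschitz functions on a product of sets of diameter at most $4\sqrt\ell$, a consequence of \cite[Theorem 4.1.1]{Ta}.
\end{proof}

\subsection{Steep zeros}
Divide $[\pi/4,3\pi/4]$ into $\lceil n^{2\eta}\rceil$ equal intervals, called \emph{windows}. A zero $\zeta$ of $V$ is \emph{steep} if $|V'(\zeta)|\ge n^{3/2}$.

\begin{lemma}\label{lem:steep}
Fix $C_1\ge0$ and let $s=\sqrt n(\log n)^{-C_1-3}$. There are $C_2$ and an event $\mathcal A$, of unconditional probability at least $1-n^{-4/5}$, on which every window contains at least $n^{1-2\eta}(\log n)^{-C_2}$ steep zeros with $|U(\zeta)|\le s$.
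\end{lemma}

\begin{proof}
Put $\varrho=s/\sqrt n$ and $X(\theta)=n^{-1/2}(U,V,V'/n)(\theta)$. Its covariance tends to $\operatorname{diag}(\frac18,\frac18,\frac1{96})$ uniformly on $[\pi/4,3\pi/4]$. Let $0\le\psi\le1$ be a fixed smooth bump, rescaled to the box $[-\varrho/2,\varrho/2]\times[-\varrho^2,\varrho^2]\times[2,3]$. Its first three derivatives are at most $\log^Cn$, so Lindeberg replacement gives $\E\psi(X(\theta))\ge c\varrho^3$.

For a window $W$, let $F$ be the sum of $\psi(X(\theta))$ over $\theta\in W\cap n^{-1}\Z$, omitting the two extreme points. Regard $F$ as a smooth function of the coefficients of $f_n$. Then $|\partial_j^2F|\le\log^Cn$, and the large sieve for these grid points gives $|\nabla F|^2\le n\log^Cn$. By the Efron--Stein inequality, $\Var F\le n\log^Cn$. Chebyshev's inequality now shows that $F\ge c\varrho^3n^{1-2\eta}$ for all windows, outside probability $n^{-1+6\eta}\log^Cn$.

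Suppose that $\|U\|_\infty,\|V\|_\infty\le\sqrt n\log n$ and $\psi(X(\theta))>0$. By Bernstein's inequality, $V'\ge n^{3/2}$ and $|U|\le s$ within distance $\varrho^2/n$ of $\theta$. Since $|V(\theta)|\le\varrho^2\sqrt n$, this neighborhood contains a zero of $V$. These neighborhoods are disjoint.
\end{proof}

\section{Gaussian components on short arcs}\label{sec:gauss}

On a short arc, a long run of signs influences $U$ only through boundedly many moments. These moments satisfy a local central limit theorem at any polynomial resolution, and this lets us split off a Gaussian field. Write $U_{\rm red}$ for the part of $U$ with red frequencies.

\subsection{The coupling}
\begin{definition}
A set $E\subset[0,\pi]$ is \emph{narrow} if there are angles $\alpha_1,\dots,\alpha_p$ with $p\le K$, integers $q\ge1$ and $2\le B\le K+1$, and a real $L$ such that
\begin{enumerate}[label=\textup{(N\arabic*)}]
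\item $\kappa^B\le|e^{iq\alpha_l}-1|\le\kappa$ for all $l$, and $q\kappa^{-3B}\le L\le n/10$;
\item the $2p$ points $\pm\alpha_l$ have mutual distances at least $1/(\kappa L)$ modulo $2\pi$;
\item every point of $E$ is within $\kappa/L$ of some $\alpha_l$.
\end{enumerate}
\end{definition}

\begin{lemma}[Gaussian component]\label{lem:couple}
There is $C_1$ such that the following holds with $\sigma=(\log n)^{-C_1}$. Let $E$ be narrow. The red signs can be coupled with independent standard Gaussians $(\gamma_\lambda)_{\lambda\in\Lambda}$ and a random function $R$ independent of $\gamma$ so that, with probability at least $1-n^{-5}$,
\[
\sup_E|U_{\rm red}-\Gamma-R|\le n^{-5},\qquad\Gamma(\theta)=\sigma\sum_{\lambda\in\Lambda}\gamma_\lambda\cos\lambda\theta .
\]
\end{lemma}

\begin{proof}
\emph{Moments.} Divide $\Lambda$ into runs $J$ of length between $L$ and $2L$. For $\lambda\in J$ put $x_\lambda=(\lambda-\min J)/L$. Let $r=\lceil10/\delta\rceil$, and let $w_\lambda\in\R^{2pr}$ have the coordinates $x_\lambda^m\cos\lambda\alpha_l$ and $x_\lambda^m\sin\lambda\alpha_l$, for $0\le m<r$ and $l\le p$. Taylor expansion of $e^{ix_\lambda L(\theta-\alpha_l)}$ gives vectors $c_J(\theta)$ of norm at most $C$ with
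\begin{equation}\label{eq:taylor}
\cos\lambda\theta=\langle w_\lambda,c_J(\theta)\rangle+O(n^{-10})\qquad(\lambda\in J,\ \theta\in E).
\end{equation}
Divide $J$ further into $\lceil\log^2n\rceil$ nearly equal runs $I$, and put $X_I=L^{-1/2}\sum_{\lambda\in I\text{ red}}u_\lambda w_\lambda$. Its characteristic function at $\omega$ is $\prod_{\lambda\in I\text{ red}}\cos y_\lambda$, where
\[
y_\lambda=L^{-1/2}\langle\omega,w_\lambda\rangle=\Re\sum_lP_l(x_\lambda)e^{i\lambda\alpha_l}.
\]
The $P_l$ are complex polynomials of degree less than $r$, and the Euclidean norm of all their coefficients is $|P|=L^{-1/2}|\omega|$.

\emph{A Gram bound.} For $m\le13/\delta$, let $I_m$ be the set of $\lambda$ such that $\lambda,\lambda+q,\dots,\lambda+mq$ are all red and lie in $I$. We claim that
\begin{equation}\label{eq:gram}
\sum_{\lambda\in I_m}y_\lambda^2\ge L|P|^2(\log n)^{-C}.
\end{equation}
The $\lambda\in I$ with $\lambda+mq\in I$ form a run of length at least $|I|/2$. By (R3) and summation by parts, we may replace the indicator of $I_m$ on this run by $4^{-m-1}$, with error $O(\sqrt L\log n\,|P|^2)$. Now $y_\lambda^2$ equals $\frac12\sum_l|P_l(x_\lambda)|^2$ plus oscillating terms. By (N2) and summation by parts, the latter contribute $O(\kappa L|P|^2)$. The former contributes at least $cL|P|^2(\log n)^{-4r}$, because the $x_\lambda$ fill an interval of length $c\log^{-2}n$ with spacing $1/L$. This proves \eqref{eq:gram}. In particular, the covariance $\Sigma_I$ of $X_I$ has its eigenvalues in $[(\log n)^{-C},C]$.

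\emph{Decay.} Choose $c_1>0$ so that $|P|\le c_1$ implies $|y_\lambda|\le1$ for all $\lambda$. In this range, \eqref{eq:gram} bounds the characteristic function by $\exp(-|\omega|^2\log^{-C}n)$.

Suppose next that $c_1<|P|\le n^{11}$. The difference $y_{\lambda+q}-y_\lambda$ has the same form as $y_\lambda$, with $P_l(x)$ replaced by $e^{iq\alpha_l}P_l(x+q/L)-P_l(x)$. By (N1), this multiplies $|P|$ by a factor in $[\kappa^B/2,2\kappa]$. So for some $m\le13/\delta$, the $m$th difference $y^{(m)}$ has coefficient norm in $[c_1\kappa^B/2,c_1]$. For $\lambda\in I_m$,
\[
|y^{(m)}_\lambda|=\dist(y^{(m)}_\lambda,\pi\Z)\le2^m\max_{0\le j\le m}\dist(y_{\lambda+jq},\pi\Z).
\]
Applying \eqref{eq:gram} to $y^{(m)}$ gives
\[
\sum_{\lambda\in I\text{ red}}\dist(y_\lambda,\pi\Z)^2\ge L\kappa^{2B}(\log n)^{-C}\ge n^\delta .
\]
Hence the characteristic function is at most $\exp(-n^\delta/2)$ in modulus.

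\emph{The density.} Let $X_I'$ be $X_I$ plus $n^{-10}$ times an independent standard Gaussian vector. This makes the range $|P|>n^{11}$ negligible. For $|\omega|\le n^{\delta/4}$ we have
\[
\prod\cos y_\lambda=e^{-\langle\omega,\Sigma_I\omega\rangle/2}\bigl(1+O(|\omega|^4/L)\bigr).
\]
Thus the characteristic functions of $X_I'$ and $\mathcal N(0,\Sigma_I)$ differ by $o(1)$ in $L^1$. By Fourier inversion, $\Sigma_I^{-1/2}X_I'$ has density at least $c$ on the ball of radius $2$.

Let $\pi_0$ be the convolution of the uniform law on the unit ball with $\mathcal N(0,\log^{-2}n\cdot\mathrm{Id})$. It has bounded density, and mass $O(e^{-c\log^2n})$ outside the ball of radius $2$. Up to this error in total variation, the law of $\Sigma_I^{-1/2}X_I'$ is therefore a mixture that gives $\pi_0$ a weight $c'>0$.

\emph{Assembly.} Outside probability $(1-c')^{\log^2n}$, at least one $I\subset J$ selects the component $\pi_0$. In that case $\sum_IX_I'$ has an independent summand $\mathcal N(0,\Sigma_I\log^{-2}n)$. Put $\Sigma_J=L^{-1}\sum_{\lambda\in J}w_\lambda w_\lambda^T$. For large $C_1$ we have $\Sigma_I\log^{-2}n\ge\sigma^2\Sigma_J$ for every $I$. Hence the law of $\sum_IX_I'$ is within $e^{-c\log^2n}$ in total variation of a convolution with $\mathcal N(0,\sigma^2\Sigma_J)$. We can therefore couple, independently for different $J$, so that outside this probability
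\[
\sum_{I\subset J}X_I'=\sigma L^{-1/2}\sum_{\lambda\in J}\gamma_\lambda w_\lambda+\rho_J,
\]
with $\rho_J$ independent of $\gamma$. Put $R(\theta)=\sqrt L\sum_J\langle\rho_J,c_J(\theta)\rangle$. The lemma follows from \eqref{eq:taylor}, on the event that all the Gaussians used are at most $\log n$ in modulus.
\end{proof}

From now on $\sigma$ is as in this lemma, and $s=\sigma\sqrt n\log^{-3}n$ as in Lemma~\ref{lem:steep}.

\subsection{Exponential moments on the whole circle}
Put $\vartheta(\theta)=\min_{1\le q\le20/\kappa}|e^{iq\theta}-1|$. An angle is \emph{exceptional} if $\vartheta(\theta)\le n^{-1+10\delta}$, and \emph{ordinary} otherwise. The exceptional angles in $[0,\pi]$ include $0$ and $\pi$, and lie in $O(\kappa^{-2})$ intervals of length $O(n^{-1+10\delta})$. By (R1),
\begin{equation}\label{eq:exc}
V\text{ has at most }n^{13\delta}\text{ exceptional zeros in }[0,\pi],\text{ with multiplicity}.
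\end{equation}
At an ordinary angle, $\Var\Gamma(\theta)=\sigma^2(n/4+O(1/\sin\theta))\ge\sigma^2n/5$.

A \emph{surrogate} on a set of ordinary zeros is a family $(\widetilde U_\zeta)$, coupled with the red signs, with two properties. Each $\widetilde U_\zeta$ has density at most $1$, and $\max_\zeta|\widetilde U_\zeta-U_{\rm red}(\zeta)|\le n^{-5}$ with probability at least $1-n^{-4}$.

\begin{proposition}\label{prop:outer}
There is a surrogate on the set of all ordinary zeros such that, for all bounded real Borel functions $\phi_\zeta$,
\[
\E\exp\sum_\zeta\phi_\zeta(\widetilde U_\zeta)\le\prod_\zeta\sup_{b\in\R}\bigl(\E e^{M\phi_\zeta(b+\Gamma(\zeta))}\bigr)^{1/M}.
\]
\end{proposition}

\begin{proof}
Let $\alpha$ be ordinary, put $\vartheta=\vartheta(\alpha)$, and let $q_0$ attain the minimum. By Dirichlet's theorem $\vartheta\le\kappa/3$. The integer $q=q_0\lfloor\kappa/\vartheta\rfloor$ satisfies $q\le20/\vartheta$ and $\kappa^2\le|e^{iq\alpha}-1|\le\kappa$. Also $\dist(2\alpha,2\pi\Z)\ge\vartheta$. So the interval of radius $\kappa^8\vartheta$ about $\alpha$ is narrow, with $p=1$, $B=2$ and $L=\kappa^{-7}/\vartheta$.

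The angles with $\vartheta(\alpha)\in[x,2x]$ lie in $O(\kappa^{-2})$ intervals of length $O(x)$, so $O(\kappa^{-10})$ narrow intervals cover them. Summing over dyadic $x$, we partition the ordinary angles into at most $n^{11\delta}$ narrow sets. Apply Lemma~\ref{lem:couple} to each set, conditionally independently given the red signs, and put $\widetilde U_\zeta=\Gamma(\zeta)+R(\zeta)$ on that set.

We use the following inequality of Chen, Dafnis and Paouris \cite[Theorem 1(i)]{CDP}. If a Gaussian vector $(g_l)$ has correlation matrix of norm at most $H$, then $\E\prod F_l(g_l)\le\prod(\E F_l(g_l)^H)^{1/H}$ for nonnegative Borel $F_l$. By \eqref{eq:sieve}, it applies to $(\Gamma(\zeta))$ with $H=C\log n$. Use the ordinary H\"older inequality across the narrow sets, and this inequality within each set, conditionally on $R$. The resulting exponent is at most $Cn^{11\delta}\log n\le M$.
\end{proof}

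\subsection{Independent noise in a window}
\begin{proposition}\label{prop:inner}
Let $E$ be a narrow set of ordinary angles that contains a window $W$. There is a surrogate on $\mathcal Z\cap E$ of the form
\[
\widetilde U_\zeta=Y_\zeta+s\xi_\zeta\quad(\zeta\in W\text{ steep}),\qquad\widetilde U_\zeta=Y_\zeta\quad\text{otherwise},
\]
where the $\xi_\zeta$ are independent standard Gaussians, independent of the whole family $Y$.
\end{proposition}

\begin{proof}
Take $\widetilde U_\zeta=\Gamma(\zeta)+R(\zeta)$ from Lemma~\ref{lem:couple}. For steep $\zeta\in W$ put
\[
L_\zeta(\theta)=\frac{V(\theta)\sin\theta}{(\cos\zeta-\cos\theta)V'(\zeta)}.
\]
The numerator is a polynomial in $\cos\theta$ of degree at most $\lfloor n/2\rfloor+1$, multiplied by $\cos(\theta/2)$ if $n$ is odd. Hence $L_\zeta$ lies in the span of the $\cos\lambda\theta$, $\lambda\in\Lambda$. It equals $1$ at $\zeta$ and vanishes on the rest of $\mathcal Z$.

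By (R2) and Bernstein's inequality, $|L_\zeta(\theta)|\le C\log n/(1+n|\theta-\zeta|)$ on $[0,\pi]$. So $\int_0^\pi|L_\zeta|\le Cn^{-1}\log^2n$, and $\sum_\zeta|L_\zeta|\le C\log^3n$ by (R1). Let $\mathcal L$ map $(c_\zeta)$ to the vector of cosine coefficients of $\sum c_\zeta L_\zeta$. The Schur test gives $\|\mathcal L\|^2\le Cn^{-1}\log^5n\le\sigma^2/s^2$.

We may therefore write $\sigma\gamma=s\mathcal L\xi+\gamma'$, where $\xi$ is standard Gaussian and $\xi,\gamma',R$ are independent. Evaluating at the zeros proves the proposition.
\end{proof}

\section{Resampling away from a window}\label{sec:resample}

We construct resamplings of the blue signs that barely change $U$ on a prescribed arc. These arcs will cover everything except a narrow set, and every resampling will still change $U$ substantially on one common window. Constants in this section are absolute.

\subsection{Labels}
Divide the positive frequencies into runs of length $\ell$, called \emph{cells}, and discard the remainder. By (R3), each cell has $m\ge\ell/5$ blue frequencies $\lambda_1<\dots<\lambda_m$. Let $y\in\{\pm1\}^m$ be their signs. A \emph{label} on the cell is a function $\Pi(y)$. Given a label, let $y'$ be a conditionally independent copy of $y$ given $\Pi(y)$, and put
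\[
g(\theta)=\sum_{p=1}^m(y_p-y_p')e^{i\lambda_p\theta},\qquad S(\theta)=\frac{\E|g(\theta)|^2}{2m}.
\]
Then $S$ is a trigonometric polynomial of degree less than $\ell$ with $0\le S\le1$. For a constant label, $S\equiv1$.

\begin{lemma}\label{lem:label}
There is an absolute $c_0\in(0,1)$ with the following property. Let $A$ be an interval of length $w\ge n^{-\beta}/2$, and let $20\eta\log n\le b\le\log n$ satisfy $wb\le c_0$. Then every cell has a label for which $\sup_A|g|\le e^{-b}$ surely and
\[
\int_0^{2\pi}\log\frac1{S(\theta)}\dd\theta\le Cwb .
\]
\end{lemma}

\begin{proof}
On $A$, the function $\sum_py_pe^{i(\lambda_p-\lambda_1)\theta}$ is within $\ell e^{-D}\le e^{-b}/4$ of its Taylor polynomial of degree less than $D=\lceil8w\ell\rceil$. These polynomials lie in the ball of radius $2\ell$, for the supremum norm on $A$, in a space of real dimension $2D$. Cover this ball by $(C\ell e^b)^{2D}$ balls of radius $e^{-b}/4$, and let $\Pi(y)$ be the first one that contains the Taylor polynomial. Then $|g|\le e^{-b}$ on $A$, and the Shannon entropy satisfies $H(\Pi)\le Cwbm$.

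Put $e_p=\E\bigl(\E[y_p\mid\Pi,y_1,\dots,y_{p-1}]^2\bigr)$. A sign with mean $x$ has entropy at most $\log2-x^2/2$, so the chain rule gives
\[
\sum_pe_p\le2H(\Pi)=:\varepsilon m .
\]
Here $\varepsilon\le Cwb\le\frac14$ if $c_0$ is small. The set $\mathcal P=\{p:e_p\le\frac12\}$ has at least $(1-2\varepsilon)m$ elements.

Factor the covariance matrix of $y-\E[y\mid\Pi]$ as $\mathsf C\mathsf C^T$, with $\mathsf C$ lower triangular. The entry $\mathsf C_{pp}^2$ is the mean square error of the best linear prediction of the $p$th coordinate from the earlier ones. This amounts to predicting $y_p$ by a function of $\Pi,y_1,\dots,y_{p-1}$, so $\mathsf C_{pp}^2\ge1-e_p$.

With $c_p(\theta)=\sum_{p'\ge p}\mathsf C_{p'p}e^{i\lambda_{p'}\theta}$ we have $S=m^{-1}\sum_p|c_p|^2$. By Jensen's formula, the mean of $\log|c_p|^2$ is at least $\log\mathsf C_{pp}^2$, which is at least $-2e_p$ for $p\in\mathcal P$. The inequality of arithmetic and geometric means gives
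\[
\frac1{2\pi}\int_0^{2\pi}\log S\ge\log\frac{|\mathcal P|}m-\frac2{|\mathcal P|}\sum_{p\in\mathcal P}e_p\ge-8\varepsilon.\qedhere
\]
\end{proof}

\subsection{Choosing the window}
Put $b_j=20\eta\log n+3j$. The $j$th resampling will need the precision $e^{-b_j}$, so it can serve an arc of length only $c_0/b_j$. The divergence of the harmonic series allows these arcs to cover the circle.

\begin{proposition}\label{prop:cover}
For a suitable absolute $K$, there are an integer $d\le C\eta\log n$, intervals $A_1,\dots,A_d$, possibly empty, a window $W$, and a narrow set $E$ of ordinary angles such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $[0,\pi]\subset E\cup A_1\cup\dots\cup A_d$ and $W\subset E$;
\item for each $j$, at least half of the cells have a label with $|g|\le e^{-b_j}$ on $A_j$ and $S\ge\frac12n^{-\eta}$ on $W$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Blocking intervals.} Cover $[0,\pi]$ by consecutive intervals $A_1,\dots,A_{d_0}$ of lengths $c_0/b_j$, with $d_0$ minimal. Then $\eta\log n\le d_0\le C\eta\log n$. Put $b_*=b_{2d_0}\le C\eta\log n$. We also use the dyadic subintervals of $[0,\pi]$, from the first generation of length at most $c_0/b_*$ to the first of length at most $n^{-\beta}$. There are at most $2\beta\log n$ such generations. Apply Lemma~\ref{lem:label} to $A_j$ with $b=b_j$, and to the dyadic intervals with $b=b_*$.

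Say that one of these intervals $A$ \emph{blocks} $\theta$ if $S(\theta)<n^{-\eta}$ for more than half of the cells. Averaging the integral bound over the cells shows that the blocked angles have measure at most $C|A|b_*/(\eta\log n)\le C|A|$.

Let $\mathcal M$ be the set of $\theta\in[0,\pi]$ with $|e^{iq\theta}-1|<\kappa^{K+1}$ for some $1\le q\le(7/\kappa)^K$. It contains the exceptional angles, has measure $O_K(\kappa)$, and consists of $O_K(\kappa^{-2K})$ intervals. So the intervals of the last generation that meet $\mathcal M$ have total length $o(1)$.

For a uniform $\theta_0\in[\pi/4,3\pi/4]$, the expected number of blocking intervals is at most $C$ among the $A_j$, and at most $C$ in each generation. By Markov's inequality, for a large absolute $K$ we can fix $\theta_0$ so that it is blocked by
\begin{itemize}
\item at most $K$ of the $A_j$;
\item at most $K\beta\log n$ dyadic intervals in all;
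\item at most $K$ intervals of the last generation, none of which meets $\mathcal M$.
\end{itemize}

\emph{Subdivision.} Cover each blocking $A_j$ by $O(1)$ intervals of the first generation, and then replace $A_j$ by the empty set, with constant labels. Bisect the blocking dyadic intervals repeatedly, down to the last generation. This produces at most $O(K)+2K\beta\log n\le d_0$ nonblocking intervals, which we list as $A_{d_0+1},\dots,A_d$. At most $K$ blocking intervals remain, and we let $E$ be their union.

Bernstein's inequality gives $|S'|\le\ell$. So $S(\theta_0)\ge n^{-\eta}$ implies $S\ge\frac12n^{-\eta}$ on the window $W$ containing $\theta_0$. Since $b_*\ge b_j$ for $j\le d$, this proves (ii). On $A_j$ we have $S\le e^{-2b_j}$, so $W$ misses every $A_j$. This proves (i).

\emph{Narrowness.} The midpoints of the intervals of $E$ have fewer than $K^2$ mutual distances. For $L=\kappa^{-4K-4-3j}$, $0\le j\le K^2$, the ranges $(\kappa/(2L),1/(\kappa L))$ are disjoint. Choose $L$ whose range contains none of these distances, and let $\alpha_1,\dots,\alpha_p$ be a maximal $1/(\kappa L)$-separated set of midpoints. Every midpoint is then within $\kappa/(2L)$ of some $\alpha_l$. Since $n^{-\beta}\le\kappa/L$, this gives (N3).

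Dirichlet's theorem gives $q\le(7/\kappa)^K$ with $|e^{iq\alpha_l}-1|\le\kappa$ for all $l$. As $\alpha_l\notin\mathcal M$, (N1) holds with $B=K+1$. For the same reason $\dist(\alpha_l,\pi\Z)\ge\kappa^{K+1}/2$, which completes (N2).
\end{proof}

\section{Factorization norms}\label{sec:factor}

The Cauchy--Schwarz inequality removes a factor of the form $\alpha(x)\alpha'(y)$ from an expectation at no cost. The norm below measures the cost of removing a general factor. We show that an exponential $e^{i\Delta}$ is cheap when $\Delta$ is well concentrated.

Let $x,y$ be independent, with $y$ taking at most $2^n$ values. For a bounded function $\Psi(x,y)$, let $\|\Psi\|_*$ be the infimum of $\sup_x|\alpha(x)|\sup_y|\alpha'(y)|$ over the representations $\Psi(x,y)=\sum_l\alpha_l(x)\alpha_l'(y)$ by finite-dimensional complex vectors, with Euclidean norms. This is a norm, and it dominates the supremum norm. Tensor products show that $\|\Psi_1\Psi_2\|_*\le\|\Psi_1\|_*\|\Psi_2\|_*$.

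Let $y'$ be an independent copy of $y$. For bounded $\Phi$, Cauchy--Schwarz gives $|\E\Phi\Psi|^2\le\sup|\alpha|^2\,\E_x|\E_y\Phi\alpha'|^2$. Expanding the square yields
\begin{equation}\label{eq:remove}
|\E\Phi\Psi|^2\le\|\Psi\|_*^2\;\E_{y,y'}\bigl|\E_x\Phi(x,y)\overline{\Phi(x,y')}\bigr| .
\end{equation}
For real functions $a$ and $b$, we have
\begin{equation}\label{eq:threshold}
\|\ind\{a(x)+b(y)<0\}\|_*\le n+1,
\end{equation}
and likewise with a weak inequality. Indeed, rank the values of $y$ by $b(y)$. For each $x$, the event is an initial segment of the ranks, hence a disjoint union of at most $n+1$ dyadic intervals. Each rank lies in $n+1$ dyadic intervals. The indicator vectors of these two families give the representation.

\begin{lemma}\label{lem:factor}
Let $\Delta$ and $Q\ge0$ be real functions of $(x,y)$ with $\|\Delta\|_*,\|Q\|_*\le n^4$. Suppose that, for some $\mu\ge1$,
\[
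\E e^{Q/(10M)}\le e^\mu,\qquad\E e^{\pm4\Delta-16MQ}\le e^{24M\mu}.
\]
Then there is $\Psi$ with $\|\Psi\|_*\le e^{M^6\mu}$ and $\E|e^{i\Delta}-\Psi|\le Ce^{-\mu}$.
\end{lemma}

\begin{proof}
We take a Taylor polynomial in $\Delta$ and damp it by a polynomial in $Q$. Put
\[
Q_0=20M\mu,\qquad m=\lceil M^3\rceil,\qquad D=\lceil1000M^2\mu\rceil,\qquad D'=\lceil D\log^2n\rceil .
\]
The Fej\'er kernel $(\sin m\varphi/(m\sin\varphi))^2$ is a polynomial $q(u)$ of degree $m-1$ in $u=m^2Q_0\sin^2\varphi$. On $[0,m^2Q_0]$ it satisfies $0\le q\le1$ and $1-u/(3Q_0)\le q(u)\le Q_0/u$. Let
\[
\psi=\sum_{j>D'/2}\binom{D'}jq^j(1-q)^{D'-j}.
\]
Then $0\le\psi\le1$ on $[0,m^2Q_0]$. By Hoeffding's inequality, $\psi$ is within $e^{-D'/18}$ of $1$ on $[0,Q_0]$, and within $e^{-D'/18}$ of $0$ on $[3Q_0,m^2Q_0]$.

Put $P=\sum_{j<D}(i\Delta)^j/j!$ and $\Psi=P\psi(Q)$. Since $\psi$ has degree at most $mD'$ and is bounded by $1$ on $[0,1]$, the absolute values of its coefficients sum to at most $C^{mD'}$. Hence
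\[
\|P\|_*\le3n^{4D},\qquad\|\Psi\|_*\le3n^{4D}(Cn^4)^{mD'}\le e^{M^6\mu}.
\]

We bound the error in three ranges, using $\Prob(Q>Q_0)\le e^{-\mu}$. On $\{Q\le3Q_0\}$,
\[
|e^{i\Delta}-\Psi|\le\frac{|\Delta|^D}{D!}+1-\psi(Q)\le4^{-D}e^{4|\Delta|}+e^{-D'/18}+\ind_{Q>Q_0},
\]
and $\E[e^{4|\Delta|}\ind_{Q\le3Q_0}]\le2e^{984M^2\mu}$. On $\{3Q_0<Q\le m^2Q_0\}$, we have $|\Psi|\le3n^{4D}e^{-D'/18}\le1$. The remaining event has probability at most $e^{\mu-2M^6\mu}$, and $|\Psi|\le e^{M^6\mu}$ on it. Each range contributes $O(e^{-\mu})$.
\end{proof}

\section{Decay of the characteristic function}\label{sec:minor}

Fix a regular environment and $t$ with $t_0=\dist(t,\pi\Z)\ge n^{-1/2+\tau}$. Expectations and probabilities in this section are conditional on the environment. We prove
\begin{equation}\label{eq:goal}
|\E e^{itD_n}|\le\Prob(\mathcal A^c)+2/n,
\end{equation}
and the same bound with the factor $\ind_{B_n=0}$. Theorem~\ref{thm:minor} follows by averaging over the environment, by Lemmas~\ref{lem:regular} and~\ref{lem:steep}.

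\subsection{Blocks and surrogates}
Take $d,A_j,W,E$ from Proposition~\ref{prop:cover}. An ordinary zero is \emph{inner} if it lies in $E$, and \emph{outer} otherwise. For each outer zero, choose $j(\zeta)$ with $\zeta\in A_{j(\zeta)}$. Put
\[
N_0=\lfloor64^{-d}n^{1-60\eta}\rfloor,\qquad N_j=\lceil16^jn^{10\eta}N_0\rceil\quad(1\le j\le d),\qquad N_{d+1}=\lfloor n^{1-5\eta}/\ell\rfloor,
\]
\[
G=\sqrt{N_0\ell},\qquad\mu=t_0^2\,2^dGn^{1/2-9\eta}.
\]
We have $2^d\le n^{C\eta}$ with $C$ absolute. So if $\eta$ is small in terms of $\tau$, then
\begin{equation}\label{eq:sizes}
N_0\ge n^{0.9},\qquad16^dn^{30\eta}\le n^{0.1},\qquad2^dG\le n^{1/2-20\eta},\qquad2^dn^\eta\le\mu\le n^{1-28\eta}.
\end{equation}

Choose disjoint families of cells $\mathcal B_0,\dots,\mathcal B_{d+1}$ with $|\mathcal B_j|=N_j$. For $1\le j\le d$, use cells and labels from Proposition~\ref{prop:cover}(ii). This is possible because we need only a vanishing proportion of the cells. In $\mathcal B_0$ and $\mathcal B_{d+1}$, use constant labels. Let $x_j$ be the vector of blue signs in $\mathcal B_j$, and let $T_j$ be their contribution to $U$. Then
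\[
U=U_{\rm red}+U^\circ+T_0+\dots+T_{d+1},
\]
where $U^\circ$ collects $u_0$ and the unused blue signs.

Use the surrogate of Proposition~\ref{prop:inner} at the inner zeros and that of Proposition~\ref{prop:outer} at the outer zeros. Both are constructed independently of the signs that are not red. Put $Z_\zeta=\widetilde U_\zeta+U^\circ(\zeta)$. Let $x$ consist of the red signs, $U^\circ$, and all variables of the couplings. Thus $x,x_0,\dots,x_{d+1}$ are independent.

Let $\mathcal G$ be the event that at least $2n^{1-3\eta}$ steep zeros in $W$ satisfy
\begin{equation}\label{eq:anchor}
|Y_\zeta+U^\circ(\zeta)|\le2s(\log n)^{1/3}.
\end{equation}
By \eqref{eq:sieve}, at most $n^{1-4\eta}$ zeros have $|\sum_jT_j(\zeta)|>s$. By (R1) and Hoeffding's inequality, outside probability $n^{-4}$, at most $n^{1-2\eta}e^{-\sqrt{\log n}}$ steep zeros in $W$ have $|\xi_\zeta|>(\log n)^{1/3}$. When the surrogate is accurate, every other zero supplied by Lemma~\ref{lem:steep} satisfies \eqref{eq:anchor}. Hence $\Prob(\mathcal G^c)\le\Prob(\mathcal A^c)+O(n^{-4})$.

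Let $\Phi^{\rm exc}=\exp(it\sum c_\zeta)$, summed over the exceptional zeros in $[0,\pi]$. For the statement with $B_n=0$, multiply $\Phi^{\rm exc}$ by the indicator that $U$ vanishes at no exceptional zero. At ordinary zeros we use the convention $\sgn0=1$. Define
\[
F_{-1}=\ind_{\mathcal G}\,\Phi^{\rm exc}\exp\Bigl(it\sum_{\zeta\text{ ordinary}}o_\zeta\sgn\Bigl(Z_\zeta+\sum_{j=0}^{d+1}T_j(\zeta)\Bigr)\Bigr).
\]
Outside probability $O(n^{-4})$, the surrogates are accurate and all the arguments of $\sgn$ exceed $n^{-5}$ in modulus. Then $U$ is nonzero at the ordinary zeros and has the same signs there. By Lemma~\ref{lem:cross}, both forms of \eqref{eq:goal} follow from
\begin{equation}\label{eq:goal2}
|\E F_{-1}|<1/n .
\end{equation}

\subsection{One differencing step}
Let $x_j'$ be a conditionally independent copy of $x_j$ given the labels of its cells. Let $T_j'$ be the corresponding polynomial, and put $a_j=T_j-T_j'$. Given such pairs, define $h_{\zeta,-1}=\sgn$ and
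\begin{equation}\label{eq:h}
h_{\zeta,j}(u)=h_{\zeta,j-1}(u+T_j(\zeta))-h_{\zeta,j-1}(u+T_j'(\zeta))\qquad(0\le j\le d+1).
\end{equation}
This is a signed sum of $2^{j+1}$ translates of $\sgn$. It has compact support and takes even integer values.

At the outer zeros we track
\[
\mathcal V_j=\sum_{\zeta\text{ outer},\ j(\zeta)\le j}\|h_{\zeta,j}\|_{L^2(\R)}^2,\qquad\mathcal V_0=0 .
\]
In the window we track the zeros at which no cancellation occurs. A zero $\zeta\in W$ \emph{survives} step $j$ if it survived the earlier steps and
\begin{itemize}
\item for $j=0$: $n^{-2\eta}G<|a_0(\zeta)|\le n^{2\eta}G$;
\item for $1\le j\le d$: the two terms in \eqref{eq:h} have disjoint supports;
\item for $j=d+1$: $|a_j(\zeta)|>n^{1/2-5\eta}$ and $|T_j(\zeta)|,|T_j'(\zeta)|\le s/2$.
\end{itemize}
If $\zeta$ survives step $j\le d$, the support of $h_{\zeta,j}$ consists of $2^j$ disjoint intervals of length $|a_0(\zeta)|$.

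The pair $(x_j,x_j')$ is \emph{good}, given the earlier pairs, if
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item at most $n^{1-4\eta}\log^2n$ zeros in $W$ are lost at step $j$;
\item for $j\le d$: $|T_j|,|T_j'|\le n^{1/2-10\eta}$ on $\mathcal Z$;
\item for $1\le j\le d$: $\mathcal V_j\le2\mathcal V_{j-1}+2n^{1-10\eta}G$.
\end{enumerate}

\begin{lemma}\label{lem:step}
For any earlier pairs, the probability that $(x_j,x_j')$ is not good is at most $\exp(-2^dn^\eta)$ for $j\le d$, and at most $\exp(-n^{1-19\eta})$ for $j=d+1$.
\end{lemma}

\begin{proof}
By \eqref{eq:sizes}, a failure probability $\exp(-\sqrt n)$ is sufficient when $j\le d$.

\emph{Property \textup{(G2)}.} Both $x_j$ and $x_j'$ are uniform, and $N_j\ell\le4^{-d}n^{1-49\eta}$. Apply Hoeffding's inequality at each zero.

\emph{Property \textup{(G3)}.} Write $h=h_{\zeta,j-1}=\sum_lc_l\sgn(\cdot-z_l)$ with $\sum|c_l|\le2^j$. Then
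\[
\|h_{\zeta,j}\|_2^2=\psi_\zeta(a_j(\zeta)),\qquad\psi_\zeta(a)=4\sum_{l,l'}c_lc_{l'}\bigl(|a|-|z_l-z_{l'}|\bigr)_+ .
\]
Given the labels, the two terms in \eqref{eq:h} are independent and identically distributed elements of $L^2(\R)$. Their inner product therefore has nonnegative mean, so $\E\|h_{\zeta,j}\|_2^2\le2\|h\|_2^2$. We use this when $j(\zeta)<j$.

If $j(\zeta)=j$, then $a_j(\zeta)$ is a sum of $N_j$ independent centered terms bounded by $e^{-b_j}$. Since $16<e^3$,
\[
\E\|h_{\zeta,j}\|_2^2\le4^{j+1}\E|a_j(\zeta)|\le4^{j+1}\sqrt{N_j}\,e^{-b_j}\le n^{-10\eta}G .
\]
Thus $\E\mathcal V_j\le2\mathcal V_{j-1}+n^{1-10\eta}G$. By Lemma~\ref{lem:convex} with $\mathsf L=4^{d+1}$, a further deviation of $n^{1-10\eta}G$ has probability at most $\exp(-\sqrt n)$.

\emph{Property \textup{(G1)}.} Summing over the cells of $\mathcal B_j$,
\[
\Var a_j(\theta)=\tfrac12\sum\E|g(\theta)|^2+\tfrac12\Re\sum\E g(\theta)^2 .
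\]
The second sum is a trigonometric polynomial of degree at most $n$ with coefficients $O(\ell)$. By \eqref{eq:sieve}, its modulus exceeds $n^{3/4}$ at no more than $n^{0.6}$ zeros, and we count these as lost. At the other zeros in $W$, the lower bounds on $S$ show that the standard deviation of $a_j(\zeta)$ is at least $c\varsigma$, with $\varsigma$ as in the table below.

Again by \eqref{eq:sieve}, the upper bounds required for survival at steps $0$ and $d+1$ fail at no more than $Cn^{1-4\eta}\log n$ zeros. Any other loss requires $a_j(\zeta)$ to fall in a set determined by the earlier pairs. This set is covered by at most $m$ intervals of length $2\rho$, where
\[
\begin{array}{c|ccc}
&m&\rho&\varsigma\\\hline
j=0&1&n^{-2\eta}G&G\\
1\le j\le d&4^j&n^{2\eta}G&4^jn^{9\eta/2}G\\
j=d+1&1&n^{1/2-5\eta}&n^{1/2-5\eta/2}
\end{array}
\]
In the middle row, the set is the difference set of the support of $h_{\zeta,j-1}$.

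Majorize the indicator of this set by a sum $\psi_\zeta$ of at most $m$ trapezoids with slopes $\pm1/\rho$. The contributions of the cells to $a_j(\zeta)$ are independent and bounded by $2\ell\le\rho$. The Berry--Esseen theorem therefore gives
\[
\E\psi_\zeta(a_j(\zeta))\le Cm\rho/\varsigma\le Cn^{-2\eta}.
\]
The window contains at most $Cn^{1-2\eta}\log n$ zeros, so $\sum_\zeta\psi_\zeta(a_j(\zeta))$ has mean at most $Cn^{1-4\eta}\log n$. By Lemma~\ref{lem:convex} with $\mathsf L=2m/\rho$, it exceeds its mean by $n^{1-4\eta}$ with probability at most
\[
C\exp\Bigl(-\frac{cn^{-8\eta}\rho^2}{m^2\ell\log n}\Bigr).
\]
This is at most $\exp(-\sqrt n)$ for $j\le d$, and at most $\exp(-n^{1-19\eta})$ for $j=d+1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:minor}}
Suppose that \eqref{eq:goal2} fails. We derive a contradiction in four steps.

\emph{Step 1: iterated Cauchy--Schwarz.} We fix good pairs for $j=0,\dots,d$ in turn, so that
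\[
F_j(x,x_{j+1},\dots,x_{d+1})=F_{j-1}(x,x_j,x_{j+1},\dots)\,\overline{F_{j-1}(x,x_j',x_{j+1},\dots)}
\]
satisfies $|\E F_j|\ge\pi_j:=2(2n)^{-2^{j+1}}$. This holds for $j=-1$ by assumption. For the induction, condition on the labels in $\mathcal B_j$ and on all the variables other than $x_j$. Cauchy--Schwarz gives
\[
2\pi_j=\pi_{j-1}^2\le|\E F_{j-1}|^2\le\E_{x_j,x_j'}|\E F_j| .
\]
By Lemma~\ref{lem:step}, the pairs that are not good have probability less than $\pi_j$. So some good pair has $|\E F_j|\ge\pi_j$.

Write $y=x_{d+1}$ and $h_\zeta=h_{\zeta,d}$. We have obtained
\begin{equation}\label{eq:lower}
\bigl|\E\,\ind_{\mathcal G}\Phi^{\rm in}\Phi^{\rm out}\Phi^{\rm exc}_d\bigr|\ge(2n)^{-2^{d+1}}.
\end{equation}
Here $\Phi^{\rm in}$ and $\Phi^{\rm out}$ are the products of $\exp(ito_\zeta h_\zeta(Z_\zeta+T_{d+1}(\zeta)))$ over the inner and the outer zeros.

By Lemma~\ref{lem:cross} and \eqref{eq:exc}, the factor $\Phi_d^{\rm exc}$ is a function, bounded by one, of at most $2^{d+1}n^{13\delta}$ three-valued signs of expressions $a(x)+b(y)$. Expanding over the sign patterns and using \eqref{eq:threshold}, we get
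\begin{equation}\label{eq:excnorm}
\|\Phi^{\rm exc}_d\|_*\le(Cn)^{2^{d+1}n^{13\delta}}\le e^\mu .
\end{equation}

\emph{Step 2: the outer zeros.} Choose $t'\equiv t\pmod\pi$ with $|t'|=t_0$. Let $X_\zeta(u)\in(-\pi,\pi]$ be congruent to $t'o_\zeta h_\zeta(u)$ modulo $2\pi$, and put
\[
\Delta=\sum_{\zeta\text{ outer}}X_\zeta(Z_\zeta+T_{d+1}(\zeta)),\qquad Q=\sum_{\zeta\text{ outer}}X_\zeta(Z_\zeta+T_{d+1}(\zeta))^2 .
\]
Since $h_\zeta$ takes even values, $\Phi^{\rm out}=e^{i\Delta}$. Each $X_\zeta$ is a step function with at most $2^{d+1}$ jumps, so $\|\Delta\|_*,\|Q\|_*\le n^4$ by \eqref{eq:threshold}.

Property (G3) gives $\mathcal V_d\le2^{d+1}n^{1-10\eta}G$. The density of $\Gamma(\zeta)$ is at most $C/(\sigma\sqrt n)$. Hence
\begin{equation}\label{eq:second}
\sum_{\zeta\text{ outer}}\sup_b\E\,t_0^2h_\zeta(b+\Gamma(\zeta))^2\le\frac{Ct_0^2\mathcal V_d}{\sigma\sqrt n}\le\mu .
\end{equation}
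The same bound holds for $X_\zeta^2\le t_0^2h_\zeta^2$.

The function $b\mapsto\E h_\zeta(b+\Gamma(\zeta))$ is an iterated difference of $b\mapsto\E\sgn(b+\Gamma(\zeta))$. The $r$th derivative of the latter is at most $C_r(\sigma\sqrt n)^{-r}$. Use (G2) for the first $r=\lceil1/\eta\rceil$ differences, and bound each remaining difference by a factor $2$. This gives
\[
|\E h_\zeta(b+\Gamma(\zeta))|\le C2^d(n^{-10\eta}/\sigma)^r\le n^{-2}.
\]
Reducing a real number $z$ to $(-\pi,\pi]$ changes it by at most $z^2$. With \eqref{eq:second}, we obtain
\begin{equation}\label{eq:first}
\sum_{\zeta\text{ outer}}\sup_b|\E X_\zeta(b+\Gamma(\zeta))|\le2\mu .
\end{equation}

Now condition on $y$ and $U^\circ$, and apply Proposition~\ref{prop:outer} twice. For $X_\zeta^2/(10M)$, use $e^{z^2/10}\le1+z^2$ on $[-\pi,\pi]$. For $\pm4X_\zeta-16MX_\zeta^2$, use $e^{z-z^2}\le1+z+z^2$ on $\R$, with $z=\pm4MX_\zeta$. By \eqref{eq:second} and \eqref{eq:first},
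\[
\E e^{Q/(10M)}\le e^\mu,\qquad\E e^{\pm4\Delta-16MQ}\le e^{8\mu+16M\mu}\le e^{24M\mu}.
\]
Since $M^6\le n^\eta$, Lemma~\ref{lem:factor} gives $\Psi$ with
\begin{equation}\label{eq:psi}
\|\Psi\|_*\le e^{n^\eta\mu},\qquad\E|\Phi^{\rm out}-\Psi|\le Ce^{-\mu}.
\end{equation}

\emph{Step 3: the inner zeros.} Let $(y,y')$ be a good pair at step $d+1$. Then
\[
\Phi^{\rm in}(x,y)\overline{\Phi^{\rm in}(x,y')}=\prod_{\zeta\text{ inner}}\exp\bigl(ito_\zeta h_{\zeta,d+1}(Z_\zeta)\bigr).
\]
Condition on $Y$ and $U^\circ$, and suppose that $\mathcal G$ holds. By Proposition~\ref{prop:inner}, the factors are now independent. By (G1), fewer than $n^{1-3\eta}$ zeros were lost in all. So at least $n^{1-3\eta}$ steep zeros satisfy \eqref{eq:anchor} and survive every step.

Let $\zeta$ be one of these zeros. By (G2), $h_{\zeta,d}$ is supported in $|u|\le n^{1/2-9\eta}$, so the two terms at the last step also have disjoint supports. Therefore $h_{\zeta,d+1}$ takes values in $\{0,\pm2\}$. Its support lies in $[-s,s]$ and has measure $2^{d+1}|a_0(\zeta)|$.

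On $[-s,s]$, the conditional density of $Z_\zeta$ lies between $s^{-1}\exp(-C(\log n)^{2/3})$ and $s^{-1}$. So the conditional probability $p$ that $h_{\zeta,d+1}(Z_\zeta)\ne0$ satisfies
\[
2^dGn^{-1/2-5\eta/2}\le p\le\tfrac12 .
\]
Since $o_\zeta=\pm1$, the squared modulus of the conditional mean of this factor is at most
\[
1-2p(1-p)(1-\cos2t)\le e^{-2p\sin^2t}.
\]
We have $|\sin t|\ge2t_0/\pi$. Multiplying over these zeros gives
\begin{equation}\label{eq:inner}
\bigl|\E_x\ind_{\mathcal G}\Phi^{\rm in}(x,y)\overline{\Phi^{\rm in}(x,y')}\bigr|\le\exp\bigl(-ct_0^22^dGn^{1/2-11\eta/2}\bigr)\le e^{-n^{3\eta}\mu}.
\end{equation}

\emph{Step 4: conclusion.} The labels in $\mathcal B_{d+1}$ are constant, so $y$ and $y'$ are independent. By Lemma~\ref{lem:step} and \eqref{eq:sizes}, they fail to form a good pair with probability at most $e^{-n^{3\eta}\mu}$. Replace $\Phi^{\rm out}$ by $\Psi$ in \eqref{eq:lower}, and remove $\Psi\Phi_d^{\rm exc}$ by \eqref{eq:remove}. Then \eqref{eq:excnorm}, \eqref{eq:psi} and \eqref{eq:inner} give
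\[
(2n)^{-2^{d+1}}\le Ce^{-\mu}+e^{2n^\eta\mu}\bigl(2e^{-n^{3\eta}\mu}\bigr)^{1/2}\le Ce^{-\mu}.
\]
This contradicts $\mu\ge2^dn^\eta$. Hence \eqref{eq:goal2} holds, and Theorem~\ref{thm:minor} is proved.\qed

\section{The local limit theorem}\label{sec:major}

It remains to treat $t$ near $0$ and near $\pi$. In view of \eqref{eq:parity}, both cases follow from a joint normal approximation for $D_n$, $f_n(1)$ and $f_n(-1)$. Probabilities are now unconditional, and constants are absolute.

\subsection{Joint normal approximation}
We use the following results of Kawada. Part (a) is \cite[Lemma 8.6, Proposition 8.21(a), and Sections 8.1 and 9.3]{Ka}, where $J$ is the smoothed current $J_{n,\delta,M}$. Part (b) is \cite[Proposition 7.3 and its proof]{Ka}.

\begin{proposition}[Kawada]\label{prop:kawada}
Put $\mathsf A_r=n^{1/200+(r+1)/25}$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item There is an even function $J(x)=\int_1^{\pi n-1}\Psi_n\bigl(\sum_{j=0}^nx_j\mathbf v_j(u)\bigr)\dd u$ on $\R^{n+1}$, where $\mathbf v_j(u)\in\R^3$ and
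\[
\|D^r\Psi_n\|_\infty\le C_r\mathsf A_r,\qquad|\mathbf v_j|\le2n^{-1/2},\qquad\int_0^{\pi n}\Bigl|\sum_jc_j\mathbf v_j(u)\Bigr|^2\dd u\le8\pi|c|^2,
\]
such that $\E J(\epsilon)=0$, $\Var J(\epsilon)=c_Ln+O(n^{399/400})$ and $\E(D_n-J(\epsilon))^2=O(n^{399/400})$.
\item The expected number of zeros of $f_n$ on the unit circle that are not roots of unity is $O(n^{-1/2})$. The $q$th cyclotomic polynomial divides $f_n$ with probability at most $2^{-\sqrt{q/2}}$.
\end{enumerate}
\end{proposition}

By the Littlewood--Offord--Erd\H{o}s inequality, each fixed point of the circle is a zero with probability $O(n^{-1/2})$. Using this for $q\le\log^3n$ and part (b) otherwise gives
\begin{equation}\label{eq:boundary}
\Prob(B_n>0)=O(n^{-1/3}).
\end{equation}

The next proof is a second-order Poincar\'e argument on the cube, in the spirit of \cite{Ch,NPR}.

\begin{lemma}\label{lem:clt}
Let $X_n=n^{-1/2}(D_n,f_n(1),f_n(-1))$. For $a\in\R^3$,
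\[
\bigl|\E e^{i\langle a,X_n\rangle}-e^{-(c_La_1^2+a_2^2+a_3^2)/2}\bigr|\le C(1+|a|)^3n^{-1/800}.
\]
\end{lemma}

\begin{proof}
Replacing $D_n$ by $J(\epsilon)$ costs $O(|a|n^{-1/800})$. For $a\ne0$ put
\[
F=|a|^{-1}\bigl(a_1J+a_2f_n(1)+a_3f_n(-1)\bigr).
\]
As $J$ is even, it is uncorrelated with $f_n(\pm1)$. So $|a|^2\Var F/n=c_La_1^2+a_2^2+a_3^2+O(|a|^2n^{-1/400})$.

\emph{Derivatives.} Differentiation under the integral and Cauchy--Schwarz give, for any partial derivative $\partial^r$ of order $r\le4$,
\[
|\partial^rJ|\le C\mathsf A_rn^{1-r/2},\qquad|\nabla\partial^rJ|\le C\mathsf A_{r+1}n^{(1-r)/2},\qquad\|\nabla^2J\|_{\rm op}\le C\mathsf A_2 .
\]
Let $\sD_jF$ be half the difference between the values of $F$ at $\epsilon_j=1$ and at $\epsilon_j=-1$. Then $\sD_jJ=\partial_jJ+O(\mathsf A_2)$, so the vector $\sD F$ has norm at most $C\mathsf A_2\sqrt n$. For $j\ne k$, Taylor's formula gives
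\[
\sD_j\sD_kJ=\partial_j\partial_kJ-\epsilon_j\partial_j^2\partial_kJ-\epsilon_k\partial_j\partial_k^2J+O(\mathsf A_4/n),
\]
while $\sD_j\sD_jJ=0$. The matrices of third derivatives here have Hilbert--Schmidt norm $O(\mathsf A_3)$. Hence the symmetric matrix $(\sD_j\sD_kF)$ has operator norm $O(\mathsf A_4)$ and rows of norm $O(\mathsf A_3)$.

The Poincar\'e inequality on the cube states that $\Var g\le\E|\sD g|^2$. Since $J$ is even, $|\E\sD_jF|\le2$. Applying the inequality to $\sD_jF$ and then to its square gives $\|\sD_jF\|_4\le C\mathsf A_3$.

\emph{The differential equation.} Let $P_\rho$ be the noise operator, which multiplies the Walsh monomials of degree $m$ by $\rho^m$. It is an averaging operator for $0\le\rho\le1$. Put $K_j=\int_0^1P_\rho\sD_jF\dd\rho$. Since $\E F=0$, the Walsh expansion gives
\[
\E Fg=\sum_j\E K_j\sD_jg\qquad\text{for every }g .
\]
In particular, $\Theta=\sum_jK_j\sD_jF$ has mean $\Var F$. The vector $(K_j)$ and the matrix $\sD_kK_j=\int_0^1\rho P_\rho\sD_k\sD_jF\dd\rho$ satisfy the same bounds as $\sD F$ and $(\sD_k\sD_jF)$. The product rule $\sD_k(gh)=g\sD_kh+h\sD_kg-2\epsilon_k\sD_kg\,\sD_kh$ therefore gives
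\[
\sqrt{\Var\Theta}\le\max|\sD\Theta|\le C\sqrt n\,(\mathsf A_2\mathsf A_4+\mathsf A_3^2)\le Cn^{0.83}.
\]
Also $\sum_j\E|K_j||\sD_jF|^2\le Cn\mathsf A_3^3=Cn^{1.495}$.

Let $\varphi(z)=\E e^{izF}$. Since $\sD_je^{izF}=ize^{izF}\sD_jF+O(z^2|\sD_jF|^2)$, we obtain, for $z\ge0$,
\[
\varphi'(z)=i\E Fe^{izF}=-z\Var(F)\varphi(z)+O(zn^{0.83}+z^2n^{1.495}).
\]
Integration gives $\varphi(z)=e^{-z^2\Var F/2}+O(z^2n^{0.83}+z^3n^{1.495})$. Take $z=|a|/\sqrt n$.
\end{proof}

\begin{lemma}[Parity]\label{lem:parity}
For $|u|\le n^{1/8000}$, we have $|\E(-1)^{\nu_n}e^{iuD_n/\sqrt n}|\le Cn^{-1/10000}$.
\end{lemma}

\begin{proof}
Let $m=\lceil n^{1/8000}\rceil$, and let $\psi(x)$ be the Fej\'er mean of order $m$ of the square wave $\sgn\sin(x/\log n)$. It is odd and bounded by $1$. Its frequencies are at most $m$, and its coefficients have absolute sum $O(\log n)$. For $|x|\le\log n$, it differs from $\sgn x$ by at most $C\log n/(m|x|)$.

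Put $X_\pm=f_n(\pm1)/\sqrt n$. The Berry--Esseen theorem gives $\E|\psi(X_\pm)-\sgn X_\pm|\le Cm^{-1}\log^2n$ and $\Prob(X_\pm=0)=O(n^{-1/2})$. By \eqref{eq:parity}, we may replace $(-1)^{\nu_n}$ by $\psi(X_+)\psi(X_-)$ with these errors.

Expand this product into exponentials and apply Lemma~\ref{lem:clt}. The Gaussian main terms cancel because $\psi$ is odd. The remaining error is $O(m^3n^{-1/800}\log^2n)$.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\tau=1/20000$. By Fourier inversion,
\[
\Prob(\nu_n=k)=\frac1{2\pi}\int_{-\pi/2}^{3\pi/2}e^{-itk}\,\E e^{it\nu_n}\dd t .
\]
By Lemma~\ref{lem:clt}, the range $|t|\le n^{-1/2+\tau}$ contributes
\[
\frac1{2\pi}\int_\R e^{-it(k-n/2)-c_Lnt^2/2}\dd t+O(n^{-1/2+4\tau-1/800})=p_n(k)+O(n^{-1/2-\tau}).
\]
By Lemma~\ref{lem:parity}, the range $|t-\pi|\le n^{-1/2+\tau}$ contributes $O(n^{-1/2+\tau-1/10000})=O(n^{-1/2-\tau})$. By Theorem~\ref{thm:minor}, the rest contributes $O(n^{-3/4})$.

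For the second statement, insert $\ind_{B_n=0}$ in the expectation. By \eqref{eq:boundary}, this changes the first two contributions by $O(n^{-1/2+\tau-1/3})$. Theorem~\ref{thm:minor} again bounds the third.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Part (i) is the second statement of Theorem~\ref{thm:main} at $k=n/2$. For (ii), sum the first statement over $|k-n/2|\le\sqrt n\log n$. The errors add up to $O(n^{-\tau}\log n)$, and the $p_n(k)$ in this range add up to $1+O(n^{-1/2})$. So both sequences have mass $O(n^{-\tau}\log n)$ outside the range. The last two assertions hold for the weights $p_n(k)$, and therefore for $\nu_n$.
\end{proof}

\end{document}
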